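\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{SL_2(\mathbb{C})}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}{\mathrm{tr}\,}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\title[The AJ Conjecture for Almost All Two-Bridge Knots]{The Noncommutative A-Ideal and the AJ Conjecture for Almost All Two-Bridge Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper shows that the colored Jones polynomials of almost every two-bridge knot determine its noncommutative A-ideal and its A-polynomial. Frohman, Gelca and Lofaro \cite{FGL} attached to a knot two left ideals in the skein algebra of the torus. The peripheral ideal deforms the A-polynomial of \cite{CCGLS}, and the formal ideal annihilates the colored Jones polynomials. They proved that the first lies in the second and asked whether the two agree. They also asked what the derivative at $t=-1$ means in terms of representations of the knot group.

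Garoufalidis \cite{Ga} went on to conjecture that the minimal recurrence of the colored Jones polynomials becomes the A-polynomial at $t=-1$. This is the AJ conjecture. It fails for certain satellites \cite{LLS,Z}. Two-bridge knots have been its main testing ground since L\^e computed their skein modules \cite{Le}. The results of \cite{Le,LT,LZ} apply to special families, or under hypotheses such as irreducibility of the curve of nonabelian characters.

We prove that the two ideals agree, and that the AJ conjecture holds in its original form, for a set of two-bridge knots $K(p,q)$ of density one. The set contains every knot with $\gcd(p,q^2-1)\leq 3$. The curve of characters is allowed to be reducible. We fall short of all two-bridge knots: the proof needs the eigenvalues of the meridian and longitude to separate generic characters, and this is false for some knots.

The proof replaces irreducibility by connectedness. We first answer the question about the derivative. For any knot, the leading coefficient of a formal solution of the skein module is the square root of the Reidemeister torsion. This was predicted in \cite{GM}, checked for the figure eight knot in \cite{CM}, and conjectured in skein theoretic form by March\'e \cite{Mar}. The torsion has poles where components of the character variety cross. Because of these poles, a recurrence that sees one component must see its neighbors, a phenomenon observed for the knot $7_4$ in \cite{GK}. We then use the fact, proved here, that the character variety of every two-bridge knot is connected.

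Section 2 contains the results on characters. Section 3 relates the skein module to the torsion. The main theorem, Theorem \ref{main}, is in section 4. We close with some open problems.

\section{Characters of Two-Bridge Knots}

\subsection{The Riley Curve}

Let $p>q>0$ be coprime odd integers. Put $d=(p-1)/2$ and $\epsilon_j=(-1)^{\lfloor jq/p\rfloor}$, so that $\epsilon_{p-j}=\epsilon_j$. Up to mirror image every nontrivial two-bridge knot is a knot $K(p,q)$, with group
\[ \langle a,b \mid wa=bw\rangle, \qquad w=a^{\epsilon_1}b^{\epsilon_2}\cdots a^{\epsilon_{p-2}}b^{\epsilon_{p-1}}. \]
The meridian is $a$. The longitude is $\bar{w}wa^{-2\epsilon}$, where $\bar w$ is $w$ written backwards and $\epsilon=\sum\epsilon_j$.

We recall some facts from \cite{Ri,Le}. Set
\[ a=\begin{pmatrix} m&1\\0&m^{-1}\end{pmatrix},\qquad b=\begin{pmatrix} m&0\\2-y&m^{-1}\end{pmatrix},\qquad x=m+m^{-1}, \]
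so that $y=\tr ab^{-1}$. Then
\begin{equation}\label{riley}
wa-bw=\begin{pmatrix}0&\phi\\(y-2)\phi&0\end{pmatrix},
\end{equation}
where $\phi\in\Z[x^2,y]$ has degree $d$ in $y$ and leading coefficient $\pm1$. At $y=2$ it equals $\pm\Delta(m^2)$, where $\Delta$ is the symmetrized Alexander polynomial. At $x=0$ its roots are the numbers $\zeta+\zeta^{-1}$ with $\zeta^p=1$, $\zeta\neq1$.

The character variety is cut out by $F=(y-2)\phi$, and $y=2$ is the line of abelian characters. Let
\[ X=\{(m,y)\in\C^*\times\C : F=0\}. \]
The discriminant of $F$ in $y$ is odd at $x^2=0$, and hence at $x^2=4$. So $F$ has distinct roots when $m=\pm1$.

Near a generic value of $m$ the roots of $F$ are holomorphic functions $y_0=2,y_1,\dots,y_d$. Let $l_0=1,l_1,\dots,l_d$ be the corresponding eigenvalues of the longitude on the $m$-eigenline of the meridian. We call the knot {\em separated} if $l_0,\dots,l_d$ are distinct functions. In that case $\prod_i(l-l_i)$ equals $(l-1)A(l,m)$ up to a factor in $\C(m)$, where $A$ is the A-polynomial. Throughout we write $m=e^u$ and $l=e^v$.

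\subsection{Connectedness}

The next proof uses Markoff maps, and a nonarchimedean form of an argument of Bowditch \cite{Bo}. The edge paths that appear in it are those in Ohtsuki's description of the ideal points \cite{O}.

\begin{theorem}\label{conn} For every two-bridge knot the curve $X$ is connected. \end{theorem}

\proof Let $\gamma_\tau$ be the curve of slope $\tau$ on the four-punctured bridge sphere, regarded as a conjugacy class in the free group on $a$ and $b$. Up to inversion, $\gamma_\infty$ is trivial, $\gamma_0$ and $\gamma_1$ are $ab$ and $ab^{-1}$ in some order, and $\gamma_{q/p}=waw^{-1}b^{-1}$. Taking determinants in (\ref{riley}) gives $2-\tr\gamma_{q/p}=(2-y)\phi^2$.

Suppose that $\sigma,\sigma'$ span an edge of the Farey tessellation, with opposite vertices $\tau,\tau'$. The Fricke relation reads
\[ \tr\gamma_\tau+\tr\gamma_{\tau'}=2x^2-\tr\gamma_\sigma\,\tr\gamma_{\sigma'}. \]
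Define $c_\tau\in\Z[\xi,\eta]$ by
\[ c_\infty=0,\qquad c_0=\xi,\qquad c_1=\eta,\qquad c_\tau+c_{\tau'}=c_\sigma c_{\sigma'}, \]
and let $\kappa=\xi^2+\eta^2$. On every Farey triangle,
\begin{equation}\label{markoff}
c_\sigma^2+c_{\sigma'}^2+c_\tau^2-c_\sigma c_{\sigma'}c_\tau=\kappa .
\end{equation}
The equations $\xi^2=2-\tr\gamma_0$ and $\eta^2=2-\tr\gamma_1$ define a surjection $(\xi,\eta)\mapsto(x^2,y)$ with $\kappa=4-x^2$. The Fricke relation and (\ref{markoff}) give $2-\tr\gamma_\tau=c_\tau^2$ for all $\tau$, by induction. So the zero set of $c=c_{q/p}$ maps onto the quotient of $X$ by the involutions $m\mapsto\pm m^{-1}$. These fix the fibers over $m=1$ and $m=\sqrt{-1}$ respectively. Every component of $X$ meets both fibers, so it is invariant. It therefore suffices to prove that $\{c=0\}$ is connected.

By induction the top degree part of $c$ is $\xi^{p-q}\eta^q$. Hence $\Pi=(c,\kappa):\C^2\to\C^2$ is a finite map. As $p$ and $q$ are coprime, $c$ is not a polynomial of degree at least two in another polynomial. By Bertini's theorem the general fiber of $c$ is irreducible.

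We claim that $\Pi$ has no critical point with $|c|\leq1$ and $|\kappa|$ sufficiently large. Otherwise a branch at infinity of the critical curve gives a point over the valued field $\C((s))$ with $|c|\leq1<|\kappa|$, and a nonzero tangent vector there with $\dot c=\dot\kappa=0$. Call a slope $\tau$ small if $|c_\tau|\leq1$, and large otherwise.

If both ends $\sigma,\sigma'$ of an edge are large, one of the opposite vertices has $|c_\tau|\geq|c_\sigma c_{\sigma'}|$. By induction every vertex on that side of the edge is large. Hence each edge separating $\infty$ from $q/p$ has a small end. Consecutive separating edges lie on a common triangle, so there is a simple edge path $\infty=\tau_0,\tau_1,\dots,\tau_k=q/p$ of small slopes. Here $k\geq2$.

Fix $0<i<k$ and let $z=c_{\tau_i}$. List the values at the neighbors of $\tau_i$ in order as $z_j$, with $z_0=c_{\tau_{i-1}}$ and $z_n=c_{\tau_{i+1}}$, $n\geq1$. Then
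\begin{equation}\label{fan}
z_n=U_n(z)z_1-U_{n-1}(z)z_0,\qquad U_n(\lambda+\lambda^{-1})=\frac{\lambda^n-\lambda^{-n}}{\lambda-\lambda^{-1}}.
\end{equation}
Equation (\ref{markoff}) gives $|z_1|=|\kappa|^{1/2}$, and its derivative gives $|\dot z_1|\leq\max(|\dot z|,|\dot z_0|)$. By (\ref{fan}), $|U_n(z)|<1$. The roots of $U_n$ are simple, so $|U_n'(z)|=1$. Differentiating (\ref{fan}) now yields
\[ |\kappa|^{1/2}\,|\dot c_{\tau_i}|\leq\max\left(|\dot c_{\tau_{i-1}}|,|\dot c_{\tau_i}|,|\dot c_{\tau_{i+1}}|\right). \]
Since $\dot c_{\tau_0}=\dot c_{\tau_k}=0$, all the $\dot c_{\tau_i}$ vanish. Then $\dot z_1=0$ too. The derivative vanishes on a whole triangle, hence at every slope. This contradiction proves the claim.

Thus for some $B$, each fiber $\{c=\delta\}$ with $|\delta|\leq1$ deformation retracts to its compact part $|\kappa|\leq B$. Suppose the compact part of $\{c=0\}$ is a union of two disjoint nonempty closed sets, and choose disjoint neighborhoods of them. The map $\Pi$ is proper and open. So for small $\delta$ the compact part of $\{c=\delta\}$ lies in the union of the neighborhoods and meets both. This is impossible, as the general fiber is connected. \qed

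\subsection{The Longitude at the Dihedral Characters}

For $\zeta^p=1$, $\zeta\neq1$, let
\[ s(\zeta)=\sum_{j=1}^{p-1}\epsilon_j\zeta^j=s(\zeta^{-1}). \]

\begin{prop}\label{slope} At the point $(\sqrt{-1},\zeta+\zeta^{-1})$ of $X$ we have $dv/du=2(s(\zeta)-\epsilon)$. This number is not zero. \end{prop}

\proof Use unit quaternions. For real $\varphi$ near $\pi/2$ the branch is given by $a=\exp(\varphi\,\mathbf{j})$ and $b=\exp(\varphi\, e^{\mathbf{i}\theta}\mathbf{j})$, with $y=2\cos^2\varphi+2\sin^2\varphi\cos\theta$. As $y$ is an even function of $x$, we have $d\theta/d\varphi=0$ at $\pi/2$, where $e^{\mathbf{i}\theta}=\zeta$.

If $\lambda$ is the image of the longitude, then $\dot\lambda\lambda^{-1}=(dv/du)\,\mathbf{j}$. Each letter contributes its exponent times its axis, conjugated by the preceding letters. Conjugation by $\zeta^i\mathbf{j}$ sends $\zeta^k\mathbf{j}$ to $\zeta^{2i-k}\mathbf{j}$. So the $j$-th letter of $\bar w$ contributes $\epsilon_j\zeta^j\mathbf{j}$. Since $\bar w=\pm\zeta^d$, the $j$-th letter of $w$ contributes $\epsilon_j\zeta^{2d+1-j}\mathbf{j}=\epsilon_j\zeta^{-j}\mathbf{j}$. The last factor contributes $-2\epsilon\,\mathbf{j}$. Finally $s(\zeta)\equiv1$ and $\epsilon\equiv0$ modulo $2$. \qed

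Write $\mu_n$ for the group of $n$-th roots of unity, and $g=\gcd(p,q^2-1)$.

\begin{prop}\label{coinc} If $s(\zeta)=s(\zeta')$ and $\zeta'\neq\zeta^{\pm1}$, then $\zeta,\zeta'\in\mu_g$. \end{prop}

\proof Congruences are modulo $2$ in $\Z[\mu_p]$. Note that $1+\zeta$ is invertible modulo $2$. Let $rq\equiv1 \pmod p$. The integer $\lfloor jq/p\rfloor$ has the parity of $j$ plus the least residue of $jq$ modulo $p$. Since $\sum_{j<p}j\zeta^j=p/(\zeta-1)$, we get
\[ \frac{s(\zeta)+1}{2}\equiv\frac1{1+\zeta}+\frac1{1+\zeta^r}\equiv\frac{[\beta]}{[\alpha]+[\beta]}. \]
Here $\zeta=\xi^2$ with $\xi\in\mu_p$, $\alpha=\xi^{r+1}$, $\beta=\xi^{r-1}$, and $[\alpha]=\alpha+\alpha^{-1}$. Note that $\alpha\neq\beta^{\pm1}$. With the same notation for $\zeta'$, the hypothesis gives
\[ [\alpha][\beta']+[\alpha'][\beta]\equiv0. \]
Thus $\alpha=1$ if and only if $\alpha'=1$, and likewise for $\beta$. In these cases $\zeta,\zeta'\in\mu_g$. Assume then that none of the four is $1$. Let $S$ be the set of roots occurring an odd number of times among the eight roots $\alpha^{\pm1}\beta'^{\pm1}$, $\alpha'^{\pm1}\beta^{\pm1}$. It is closed under inversion and does not contain $1$, so it has even size.

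Suppose $S$ is empty. Then $\{\alpha,\beta'\}=\{\alpha',\beta\}$ up to inverting elements, so $\alpha'=\alpha^{\pm1}$ and $\beta'=\beta^{\pm1}$. The signs differ, since $\zeta'\neq\zeta^{\pm1}$. After inverting $\zeta'$ if necessary, $\zeta'=\zeta^r$ and $\zeta'^r=\zeta$. Hence $\zeta,\zeta'\in\mu_g$.

It remains to show that $S$ is empty. We use Mann's method \cite{Man}. Call a set of roots of odd order {\em null} if its sum is $\equiv0$. A nonempty null set has at least three elements. Take a minimal nonempty null set with at most eight elements, and rotate it into $\mu_n$ with $n$ least. Then $n$ is square-free, since if $\ell^2\mid n$ the intersection with each coset of $\mu_{n/\ell}$ is null. Let $\ell$ be the largest prime factor of $n$. Write the set as $\bigcup_{\eta\in\mu_\ell}\eta S_\eta$ with $S_\eta\subset\mu_{n/\ell}$. The $S_\eta$ have congruent sums, and none is empty, by the two minimality assumptions. So $\ell\leq7$, and if $\ell=3$ the set is $\mu_3=\{1,\omega,\omega^2\}$.

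If $\ell$ is $5$ or $7$, some $S_\eta$ is a single point, which we may take to be $1$. The symmetric difference of any $S_\eta$ with $\{1\}$ is null. It lies in $\mu_3$ if $\ell=5$ and has at most three elements if $\ell=7$. So each $S_\eta$ is $\{1\}$ or $\{\omega,\omega^2\}$.

Now suppose that $S$ is not empty. It cannot be a union of cosets of $\mu_3$ and $\mu_5$, for the latter would be closed under inversion and would contain $1$. Two cases are left.

In the first, $S$ is minimal. Being closed under inversion, it lies in $\mu_{3\ell}$ and has the form above without rotation. It has six or eight elements, so the eight roots are the elements of $S$, each taken once, and possibly two copies of $1$. In particular $\alpha,\alpha'\in\mu_{3\ell}$. The number of $S_\eta$ equal to $\{\omega,\omega^2\}$ is $|S|-\ell$, which is odd. So $3\mid p$, and two or six of the eight roots have order divisible by $3$. Exactly one of $r\pm1$ is divisible by $3$, say $r-1$. Then $\beta$ and $\beta'$ have order prime to $3$, and the number of such roots is a multiple of four. This is a contradiction.

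In the second, $S=\nu\mu_3\cup\nu^{-1}\mu_3$ for some $\nu$. Two of the eight roots are $1$, and by symmetry we may assume $\beta'=\alpha^{\pm1}$. Then $\{\alpha',\beta\}=\{\alpha^2,\omega\}$ up to inverting elements. Let $n$ be the order of $\alpha$ and $\ell$ a prime factor of $n$. One of the pairs $(\alpha,\beta)$, $(\alpha',\beta')$ consists of two roots of order $n$. This forces $\ell\nmid r^2-1$, and so $\ell\neq3$. The orders in the other pair must then be divisible by the same power of $\ell$. But they are $3$ and $n$. \qed

\begin{theorem}\label{sep} The knot $K(p,q)$ is separated if $\gcd(p,q^2-1)\leq3$. Among the pairs $(p,q)$ with $p\leq N$, the proportion for which $K(p,q)$ is separated tends to $1$ as $N\to\infty$. \end{theorem}

\proof The first statement follows from Propositions \ref{slope} and \ref{coinc}. For the second, the number of pairs with a given value of $g$ is $O(N^2g^{-3/2})$, uniformly in $g$, because $q^2\equiv1$ has $O(g^{1/2})$ solutions modulo $g$. So we may fix $g$ and $\zeta,\zeta'\in\mu_g\setminus\{1\}$ with $\zeta'\neq\zeta^{\pm1}$. We must show that the pairs with $g\mid p$ and $s(\zeta)=s(\zeta')$ have density zero.

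Let $f(i)=\mathrm{Re}(\zeta^i-\zeta'^i)$, $E=g\Z\times\Z$ and $E_0=g\Z\times2\Z$. Consider paths in the plane that have their ends in $E$ and avoid $\Z^2\setminus E$. Give such a path the weight $(-1)^jf(i)$ for each crossing of $\{i\}\times(j,j+1)$ from left to right, and the opposite weight for a crossing from right to left. The total weight is unchanged by homotopy, by translation by $E_0$, and by $z\mapsto-z$. For primitive $z\in E\setminus E_0$ let $\delta(z)$ be the weight of the segment from $0$ to $z$. Then $\delta(p,q)=s(\zeta)-s(\zeta')$.

The principal congruence subgroup $\Gamma$ of level $2g$ preserves $E$, $E_0$ and the weights of small loops around the punctures. So for $\gamma\in\Gamma$, the change of weight of a path from $0$ to $z$ under $\gamma$ is a function $\Phi(z)$ of $z$ alone. It is even, and $\Phi(z+z_0)=\Phi(z)+\Phi(z_0)$ for $z_0\in E_0$. Hence $\Phi$ vanishes on $E_0$ and is constant on $E\setminus E_0$. That is,
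\[ \delta(\gamma z)=\delta(z)+\chi(\gamma) \]
for a homomorphism $\chi:\Gamma\to\mathbb{R}$.

To see that $\chi\neq0$ it is enough to show that $\delta$ is unbounded, as $\Gamma$ has finitely many orbits of primitive vectors. Let
\[ W(x)=\int_0^1(-1)^{\lfloor x+s\rfloor}ds=\frac4{\pi^2}\sum_{k\ \mathrm{odd}}\frac{e^{\pi \sqrt{-1}\,kx}}{k^2}. \]
Write $\zeta=e^{2\pi\sqrt{-1}\,k/g}$ with $k$ odd, and define $k'$ likewise. As $n\to\infty$ through multiples of $g$,
\[ \frac{\delta(ng,2n+1)}{n}\to\sum_{i\bmod g}f(i)W(2i/g)=\frac1{g\sin^2(\pi k/2g)}-\frac1{g\sin^2(\pi k'/2g)}\neq0. \]

For $n\geq1$, the subgroup $\Gamma_n=\chi^{-1}(n\chi(\Gamma))$ is normal, of finite index at least $n$. Each $\Gamma$-orbit splits into $[\Gamma:\Gamma_n]$ orbits of $\Gamma_n$, and $\delta$ has zeros on at most one of them. An orbit of primitive vectors under a finite index subgroup of $SL_2(\Z)$ is asymptotically equidistributed in the plane, with respect to a multiple of Lebesgue measure \cite{V}. Our orbits are permuted transitively by area preserving linear maps, so they have equal densities. The zeros of $\delta$ therefore have upper density at most $1/n$, for every $n$. \qed

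\subsection{The Torsion Form}

For the moment let $Y$ be the exterior of any knot. Fix a Heegaard splitting $Y=U\cup_\Sigma V$ of genus $k$. Here $U$ is a ball with $k$ one-handles, and $V$ is $\partial Y\times I$ with $k-1$ one-handles attached inside a disk. By stabilizing, and sliding each new handle over an old one, we arrange that $\pi_1(U)$ and $\pi_1(V)$ still surject onto $\pi_1(Y)$ when any one handle is removed.

Let $\rho:\pi_1(Y)\to\G$ be nonabelian, with $m\neq\pm1$. Its centralizer is $\pm1$. So for $Z=\Sigma,U,V$ the representations of $\pi_1(Z)$ near $\rho$, modulo conjugation near the identity, form a smooth germ $\X_Z$. The dimensions are $6k-6$, $3k-3$ and $3k-2$. Each germ has a volume form $\omega_Z$. On $\X_\Sigma$ it is the Liouville form of the symplectic structure \cite{Go}. On $\X_U$ it is the Haar form of $\G^k$ divided by that of $\G$. On $\X_V$ we diagonalize the peripheral subgroup, and divide $du\,dv$ times the Haar form of $\G^{k-1}$ by the Haar form of the diagonal torus.

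By van Kampen's theorem, the scheme $\X_U\cap\X_V$ is the corresponding germ $\X_Y$. Where the intersection is transverse, that is, where $\dim H^1(Y;\mathrm{Ad}\rho)=1$, it is a curve carrying the $1$-form
\[ \Omega=\omega_U\,\omega_V/\omega_\Sigma . \]
Up to a constant, $\Omega$ is the adjoint Reidemeister torsion of $Y$, by the gluing formula for torsion \cite{P,W}. Our proofs use only the definition just given.

\begin{prop}\label{unit} For a two-bridge knot, $(\partial\phi/\partial y)\,\Omega/du$ is a unit at every point of the curve $\phi=0$ with $m\neq\pm1$. \end{prop}

\proof The matrices $a$ and $b$ do not commute at such a point, even if $y=2$. If we let $b$ have its own eigenvalue $m'$, they form a slice for conjugation. In this slice the relation $wa=bw$ generates the ideal $(m'-m,\phi)$, by comparing traces and using (\ref{riley}). So $\X_Y$ is the germ of the plane curve $\phi=0$. In particular $\X_U\cap\X_V$ has the expected dimension. By adjunction its dualizing sheaf is generated by $\Omega$. It is also generated by $du/(\partial\phi/\partial y)$. \qed

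\section{Noncommutative Characters and Torsion}

\subsection{The Two Ideals}

Let $R=\C[t^{\pm1}]$. Denote by $K_t(Z)$ the Kauffman bracket skein module over $R$ of a $3$-manifold $Z$, or of the cylinder over a surface $Z$. At $t=-1$ a skein becomes a function on characters, a knot going to minus its trace \cite{B}.

Let $\T$ be the $R$-algebra generated by $l^{\pm1}$ and $m^{\pm1}$ with $lm=t^2ml$, and put $e_{j,k}=t^{-jk}l^jm^k$. By \cite{FG}, $K_t(\partial Y)$ is the subalgebra $\T^\Theta$ fixed by $e_{j,k}\mapsto e_{-j,-k}$. We take the signs of \cite{Le}, so that the $(j,k)$ curve is $(-1)^{j+k}(e_{j,k}+e_{-j,-k})$. At $t=-1$, $l$ and $m$ are then the eigenvalues used above.

The algebra $\T$ acts on sequences by $(lf)(n)=f(n+1)$ and $(mf)(n)=t^{2n}f(n)$. For $z\in K_t(Y)$, let $\langle z\rangle(n)$ be $(-1)^{n-1}$ times the bracket in $S^3$ of $z$ together with the zero-framed knot, colored by the $(n-1)$-st Jones--Wenzl idempotent. The map $z\mapsto\langle z\rangle$ is $\T^\Theta$-linear, and $J=\langle\emptyset\rangle$ is the colored Jones function. The {\em peripheral ideal} $\mathcal{I}$ and the {\em formal ideal} $\mathcal{F}$ are the annihilators in $\T^\Theta$ of $\emptyset$ and of $J$ \cite{FGL,Ga}. The noncommutative A-ideal is obtained from $\mathcal{I}$ by extension and contraction.

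The operators in the skew Laurent ring $\C(t,m)[l^{\pm1}]$ that annihilate $J$ for large $n$ form a principal left ideal. Its generator of least degree in $l$, scaled to have coprime polynomial coefficients, is the {\em recurrence polynomial} $\alpha(t,l,m)$. The AJ conjecture says that $\alpha(-1,l,m)$ equals $(l-1)A(l,m)$ up to a nonzero factor in $\C(m)$.

\subsection{Annuli in a Heegaard Splitting}

From now on $t=-e^{h/2}$. The multicurves form a basis of $K_t(\Sigma)$. We use this basis to regard functions on the characters of $\Sigma$ as skeins, and write $*$ for the skein product. Then
\begin{equation}\label{star}
f*f'=ff'+\frac h2\{f,f'\}+O(h^2),
\end{equation}
where the bracket is a nonzero multiple of Goldman's \cite{BFK}. The first order term is antisymmetric because reflecting the cylinder reverses products and sends $h$ to $-h$. Write $H_f=\{f,\cdot\}$.

\begin{prop}\label{annuli} Let $\rho$ be irreducible, and let $Z$ be $U$ or $V$. The ideal of $\X_Z$ in $\X_\Sigma$ is generated by functions $r=\gamma-\gamma'$, where $\gamma,\gamma'\subset\Sigma$ are simple closed curves that are isotopic in $Z$ as framed knots, and $H_r$ is tangent to $\X_Z$ and preserves $\omega_Z$. \end{prop}

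\proof Cut $Z$ along the cocore $D$ of a handle, and put the base point in one of the two copies of $D$. Let $\delta$ be a simple based loop on the surgered surface that misses the other copy. Push it off $D$ on either side, to get $\gamma$ and $\gamma'$. Let $\xi(\delta)$ be the traceless part of the holonomy of $\delta$.

By Goldman's formula \cite{Go}, $H_\gamma$ is Poincar\'e dual to a fixed multiple of the twisted cycle $\gamma\otimes\xi(\gamma)$. The curves $\gamma$, $\gamma'$ and $\partial D$ bound a pair of pants. So along $\X_Z$, the field $H_r$ is dual to a multiple of $\partial D\otimes\xi(\delta)$. It multiplies the generator through the handle by $\xi(\delta)$ infinitesimally, and fixes the other generators. Since $\delta$ does not involve that generator, $\omega_Z$ is preserved.

The cycles $\partial D\otimes\xi$, for all handles and all $\xi\in\mathfrak{sl}_2$, span the kernel of $H_1(\Sigma;\mathrm{Ad}\rho)\to H_1(Z;\mathrm{Ad}\rho)$. This kernel is the conormal space of $\X_Z$. So it remains to see that the $\xi(\delta)$ span $\mathfrak{sl}_2$. By our choice of splitting, $\rho$ is irreducible on the surgered surface. Hence its standard generators give a subspace contained in no Borel subalgebra. If this subspace is proper, it is spanned by some $\xi(\delta_1)$ and $\xi(\delta_2)$, and does not contain their commutator. A suitable product of $\delta_1^{\pm1}$ and $\delta_2^{\pm1}$ is simple, and supplies the missing direction. \qed

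\subsection{Formal Solutions}

Let $\mathcal{O}$ be the ring of holomorphic germs at a point $u_0$ with $e^{u_0}\neq\pm1$. Let $\rho_u$ be a holomorphic family of irreducible representations with meridian eigenvalue $e^u$ and $\dim H^1(Y;\mathrm{Ad}\rho_u)=1$. Choose $S\in\mathcal{O}$ so that $e^{S'}$ is the longitude eigenvalue. Then $\T$ acts on $e^{S/h}\mathcal{O}[[h]]$, with $m=e^u$ and with $l$ the shift $u\mapsto u+h$.

A Laurent polynomial $P(l,m)$ has a unique lift to $\T$ that is a constant linear combination of the $e_{j,k}$. Checking on each $e_{j,k}$ we find
\begin{equation}\label{wkb}
P\cdot(e^{S/h}B)=e^{S/h}\left(PB+h\left(P_vB'+\tfrac12(P_v)'B\right)+O(h^2)\right).
\end{equation}
Here $P$ and $P_v=\partial P/\partial v$ are evaluated on the curve $v=S'(u)$, and primes are derivatives along it.

A {\em formal solution} along $\rho_u$ is a $\T^\Theta$-linear map $\Psi:K_t(Y)\to e^{S/h}\mathcal{O}[[h]]$ such that, for some nonzero $a\in\mathcal{O}$ and all $z$,
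\[ \Psi(z)=e^{S/h}\left(a(u)\,z(\rho_u)+O(h)\right). \]
We call $a$ its {\em amplitude}.

\begin{theorem}\label{torsion} For any knot and any formal solution, $a^2du$ is a constant multiple of the torsion form $\Omega$. \end{theorem}

\proof Move $u_0$ to a generic point. Choose a function $P$ on the characters of $\partial Y$ that vanishes along the family and has $P_v\neq0$. Write it as a combination of multicurves in the punctured torus that $\Sigma$ shares with $\partial Y\times I$, and so regard it as a function on $\X_\Sigma$. By Goldman's formula $H_P$ is tangent to $\X_V$ and moves only $u$ and $v$. It moves them by the Hamiltonian field of $P$ for $\{v,u\}=1$, since $lm=e^hml$. Hence it preserves $\omega_V$.

Let $r_i$ and $r_j'$ be the functions given by Proposition \ref{annuli} for $U$ and $V$. As $P$ vanishes on the transverse intersection $\X_U\cap\X_V$, there are regular functions $z$, $f_i$, $f_j'$ with $z(\rho_{u_0})\neq0$ and
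\[ zP=\sum f_ir_i+\sum f_j'r_j' . \]
The products $f_i*r_i$ and $r_j'*f_j'$ are zero in $K_t(Y)$, because in each of them the difference of isotopic curves lies next to the piece where the isotopy takes place. By (\ref{star}), modulo $h^2$ we have in $K_t(Y)$
\begin{equation}\label{xi}
P\cdot z=\frac h2\,\Xi,\qquad \Xi=\sum\{r_i,f_i\}+\Big(\{P,z\}-\sum\{r_j',f_j'\}\Big).
\end{equation}

Let $f=\sum f_ir_i$. Let $\mathcal{L}=\X_V\cap\{P=0\}$, with the volume form $\omega_{\mathcal L}=\omega_V/dP$. On $\X_U$ we have $H_f=\sum f_iH_{r_i}$. On $\mathcal{L}$ we have $H_f=zH_P-\sum f_j'H_{r_j'}$. The fields $H_P$ and $H_{r_j'}$ are tangent to $\mathcal{L}$ and preserve $\omega_{\mathcal L}$. So $H_f$ is tangent to $\X_U$ and to $\mathcal{L}$, and its divergences there are the two summands of $\Xi$.

Along $\X_Y$ there is an exact sequence
\[ 0\to T\X_Y\to T\X_U\oplus T\mathcal{L}\to T\X_\Sigma\xrightarrow{df}\C\to0, \]
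which is preserved by the flow of $H_f$. Since $df=z\,dP$ on $T\X_V$, the forms $\omega_U$, $\omega_{\mathcal L}$ and $\omega_\Sigma$ induce $\pm z\Omega$ on $\X_Y$. The flow preserves $\omega_\Sigma$. Therefore $\Xi$ restricts to the divergence of $H_f=zP_v\,d/du$ with respect to $z\Omega$. Writing $\Omega=T\,du$,
\[ \Xi=\frac{(z^2P_vT)'}{zT}. \]
On the other hand, applying $\Psi$ to (\ref{xi}) and using (\ref{wkb}) gives
\[ \Xi=\frac{(z^2P_va^2)'}{za^2}. \]
So $a^2$ and $T$ have the same logarithmic derivative. \qed

\section{Relation with the Colored Jones Polynomials}

We need two published results. The first is L\^e's theorem \cite{Le} that for $K(p,q)$ the module $K_t(Y)$ is free of rank $d+1$ over $R[x]$, where $-x$ is the meridian. Its reduction at $t=-1$ is $\C[x,y]/(F)$. The second is the loop expansion \cite{BG,Ro}. There are Laurent polynomials $P_0=1,P_1,P_2,\dots$ such that
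\[ \psi(u,h)=(m-m^{-1})\sum_{k\geq0}\frac{P_k(m^2)}{\Delta(m^2)^{2k+1}}\,h^k \]
satisfies $\psi(nh,h)=(t^2-t^{-2})J(n)$ in $\C[[h]]$ for every $n\geq1$.

\begin{theorem}\label{main} Let $K(p,q)$ be separated. Then:
\begin{enumerate}
\item the map $z\mapsto\langle z\rangle$ is injective on $K_t(Y)$, and $\mathcal{I}=\mathcal{F}$;
\item the recurrence polynomial has order $(p+1)/2$, and the AJ conjecture holds;
\item if $\alpha=\alpha_0+h\alpha_1+O(h^2)$, with $\alpha_0$ and $\alpha_1$ lifted as in (\ref{wkb}), then the torsion $\Omega=T\,du$ satisfies
\[ \alpha_1=-\frac1{2T}\,\frac{d}{du}\left(T\,\frac{\partial\alpha_0}{\partial v}\right) \]
on the curve of nonabelian characters.
\end{enumerate}
In particular these statements hold whenever $\gcd(p,q^2-1)\leq3$, and they hold for a set of pairs $(p,q)$ of density one.
\end{theorem}

\proof The last sentence follows from the rest by Theorem \ref{sep}.

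{\em Localization.} For $m_0\neq0,\pm1$ let $D_{m_0}$ be the local ring of $\C[t,m]$ at $(-1,m_0)$. Let $\bar D$ be the local ring at the prime $(t+1)$. Let $D$ be one of these rings or $\C(t,m)$. It is preserved by $m\mapsto t^{\pm2}m$. Multiplication $D\otimes_{R[x]}\T^\Theta\to D[l^{\pm1}]$ is bijective, since in degrees $\pm j$ its determinant is the unit $m-m^{-1}$; compare \cite{LT}. So
\[ M_D=D\otimes_{R[x]}K_t(Y)=D[l^{\pm1}]\otimes_{\T^\Theta}K_t(Y) \]
is free of rank $d+1$ over $D$, and $l$ acts on it by a semilinear automorphism. Write $M$ for $M_{\C(t,m)}$. It contains $K_t(Y)$.

The reduction of $M_{\bar D}$ at $t=-1$ is $\C(m)[y]/(F)$, where $l$ acts as multiplication by the longitude eigenvalue. As the $l_i$ are distinct, this element generates the algebra. Hence $\emptyset,l\emptyset,\dots,l^d\emptyset$ is a basis of $M_{\bar D}$. The annihilator of $\emptyset$ in $M$ is thus generated by a monic operator $\hat A\in\bar D[l]$ of order $d+1$, which reduces to $\prod(l-l_i)$.

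Extend $\langle\,\cdot\,\rangle$ to $M$, with values in germs of sequences at infinity, and let $Q$ be the image. Its dimension $r$ is the order of $\alpha$. We will show that $r=d+1$. Then $M=Q$, and $\alpha$ is $\hat A$ times a unit of $\bar D$. This gives (1) and (2).

{\em Formal solutions.} Fix a generic $u_0$ and extend scalars from $D_{e^{u_0}}$ to $\mathcal{O}[[h]]$. Since the $l_i(u_0)$ are distinct, we can diagonalize $l$ order by order in $h$. The module becomes a sum of rank one modules, with $l$ acting on the $i$-th generator by $l_i+O(h)$. Solving these first order equations gives maps $\Psi_0,\dots,\Psi_d$ with
\[ \Psi_i(z)=e^{S_i/h}\left(a_i\,z(m,y_i)+O(h)\right),\qquad e^{S_i'}=l_i,\quad a_i\neq0. \]
For $i\geq1$, Theorem \ref{torsion} shows that $a_i^2$ is a constant times $\Omega/du$.

Let $\mathcal{M}$ be the field of fractions of $\mathcal{O}$. Over $\mathcal{M}((h))$ the rank one summands are pairwise nonisomorphic, because $B(u+h,h)/B(u,h)=1+O(h)$ for every nonzero $B$. Hence $Q$ becomes the sum of the summands indexed by a set $I$ of size $r$, and $\Psi_i$ factors through $Q$ for $i\in I$.

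The power series $\alpha\psi$ vanishes on $u=nh$ for all large $n$, so it is zero. Thus $J\mapsto\psi$ defines a nonzero homomorphism $Q\to\mathcal{M}((h))$, which must be a constant multiple of $\Psi_0$. We conclude that $0\in I$, and that $a_0$ is a constant times $(m-m^{-1})/\Delta(m^2)$.

The image $Q_{\bar D}$ of $M_{\bar D}$ is free of rank $r$. Its reduction is the quotient of $\C(m)[y]/(F)$ by an $l$-invariant subspace, that is, by an ideal. Evaluation at $y_i$ factors through it for $i\in I$. So the ideal is generated by
\[ \prod_{i\in I}(y-y_i)=(y-2)\phi_1, \]
where $\phi=\pm\phi_1\phi_2$ with $\phi_1,\phi_2\in\C[m^{\pm1}][y]$ monic. Choose skeins $z_0,\dots,z_{r-1}$ that reduce to $1,y,\dots,y^{r-1}$. They form a basis of $Q_{\bar D}$.

{\em The determinant.} The map $\det\Psi=\big(\bigwedge_{i\in I}\Psi_i\big)$ on the line $\bigwedge^rQ$ commutes with $l$. Its value on $z_0\wedge\dots\wedge z_{r-1}$ is $e^{S/h}(W+O(h))$, where $S=\sum_{i\in I} S_i$ and
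\[ W=\prod_{i\in I}a_i\prod_{i<j\ \mathrm{in}\ I}(y_j-y_i). \]
By the formulas for the $a_i$, the function $W^2$ is rational in $m$. We claim that it has no pole at any $m_0\neq0,\pm1$.

Let $\Lambda\subset\bigwedge^rQ$ be the image of $\bigwedge^rM_{D_{m_0}}$. It is finitely generated and $l\Lambda=\Lambda$. As $D_{m_0}$ is a unique factorization domain, there is a smallest cyclic module $D_{m_0}\varepsilon$ containing $\Lambda$. It too is preserved by $l$. So $l\varepsilon=\lambda\varepsilon$ for a unit $\lambda=\lambda_0(1+h\lambda_1+\cdots)$ of $D_{m_0}$. We have $z_0\wedge\dots\wedge z_{r-1}=G\varepsilon$, where $G\in D_{m_0}$ is a unit of $\bar D$. Therefore $\det\Psi(\varepsilon)=e^{S/h}(B+O(h))$ with $W=G(-1,m)B$. Expanding the equation $l\varepsilon=\lambda\varepsilon$ to first order gives
\[ \frac{B'}{B}=\lambda_1-\frac{\lambda_0'}{2\lambda_0}. \]
The right side is a rational function that is regular at $m_0$. So $B^2$ has neither a zero nor a pole there, and the claim follows.

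We now compute $W^2$ up to units at $m_0$. The squared Vandermonde determinant is $\phi_1(2)^2\,\mathrm{disc}(\phi_1)$. The factor $a_0^2$ is $\phi_1(2)^{-2}\phi_2(2)^{-2}$. By Proposition \ref{unit}, the product of the other $a_i^2$ is the inverse of $\mathrm{disc}(\phi_1)\,\mathrm{Res}(\phi_1,\phi_2)$. Altogether,
\[ W^2=\frac{\mathrm{unit}}{\phi_2(2)^2\,\mathrm{Res}(\phi_1,\phi_2)}. \]
By the claim, the curves $(y-2)\phi_1=0$ and $\phi_2=0$ do not meet when $m\neq\pm1$. They do not meet when $m=\pm1$ either, since there $F$ has distinct roots. But their union $X$ is connected, by Theorem \ref{conn}. Hence $\phi_2=1$ and $r=d+1$.

Finally, $\alpha$ now annihilates every $\Psi_i(\emptyset)$. Formula (\ref{wkb}) and Theorem \ref{torsion} give (3). \qed

The roots of $\alpha_0$ are simple, so (3) is a first order differential equation for $T$. For these knots, then, the recurrence polynomial at $t=-1$ is the A-polynomial, and its derivative there determines the torsion up to a constant on each component.

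\section{Problems That Remain}

The knots left out all have $\gcd(p,q^2-1)>3$. Some of them, such as the torus knots with $p\geq5$ and the knot $7_4$, really are not separated. When two branches have the same longitude, the module $Q$ might retain only a linear combination of their formal solutions, and that combination might vanish on the empty skein. Can this make a factor of the A-polynomial disappear from the recurrence of a two-bridge knot?

Theorem \ref{torsion} is valid for all knots, and the determinant argument rests mainly on finite generation of the skein module over the meridian. Which knots without closed essential surfaces have a connected character variety? When the Alexander polynomial is trivial the abelian line is a connected component by itself, so a different mechanism is needed to reach the other characters.

By part (3) of Theorem \ref{main}, the colored Jones polynomials of a separated knot determine the order of the torsion form at every ideal point. How much of the incompressible surface dual to that point, beyond its boundary slope, can be read from this order?

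\begin{thebibliography}{CCGLS}
\bibitem[BG]{BG} D. Bar-Natan, S. Garoufalidis, {\em On the Melvin--Morton--Rozansky conjecture}, Invent. Math. {\bf 125} (1996).
\bibitem[Bo]{Bo} B. H. Bowditch, {\em Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. {\bf 77} (1998).
\bibitem[B]{B} D. Bullock, {\em Rings of $SL_2(\C)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. {\bf 72} (1997).
\bibitem[BFK]{BFK} D. Bullock, C. Frohman, J. Kania-Bartoszy\'nska, {\em Understanding the Kauffman bracket skein module}, J. Knot Theory Ramifications {\bf 8} (1999).
\bibitem[CM]{CM} L. Charles, J. March\'e, {\em Knot state asymptotics II: Witten conjecture and irreducible representations}, Publ. Math. IH\'ES {\bf 121} (2015).
\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. D. Long, P. B. Shalen, {\em Plane curves associated to character varieties of 3-manifolds}, Invent. Math. {\bf 118} (1994).
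\bibitem[FG]{FG} C. Frohman, R. Gelca, {\em Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. {\bf 352} (2000).
\bibitem[FGL]{FGL} C. Frohman, R. Gelca, W. Lofaro, {\em The A-polynomial from the noncommutative viewpoint}, Trans. Amer. Math. Soc. {\bf 354} (2002).
\bibitem[Ga]{Ga} S. Garoufalidis, {\em On the characteristic and deformation varieties of a knot}, Geom. Topol. Monogr. {\bf 7} (2004).
\bibitem[GK]{GK} S. Garoufalidis, C. Koutschan, {\em Irreducibility of $q$-difference operators and the knot $7_4$}, Algebr. Geom. Topol. {\bf 13} (2013).
\bibitem[Go]{Go} W. M. Goldman, {\em Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. {\bf 85} (1986).
\bibitem[GM]{GM} S. Gukov, H. Murakami, {\em $SL(2,\C)$ Chern--Simons theory and the asymptotic behavior of the colored Jones polynomial}, Lett. Math. Phys. {\bf 86} (2008).
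\bibitem[Le]{Le} T. T. Q. L\^e, {\em The colored Jones polynomial and the A-polynomial of knots}, Adv. Math. {\bf 207} (2006).
\bibitem[LT]{LT} T. T. Q. L\^e, A. T. Tran, {\em On the AJ conjecture for knots}, Indiana Univ. Math. J. {\bf 64} (2015).
\bibitem[LZ]{LZ} T. T. Q. L\^e, X. Zhang, {\em Character varieties, A-polynomials and the AJ conjecture}, Algebr. Geom. Topol. {\bf 17} (2017).
\bibitem[LLS]{LLS} J. Li, Y. Li, H.-Y. Sun, {\em Whitehead doubles and the failure of the AJ conjecture}, preprint, arXiv:2611.24826.
\bibitem[Man]{Man} H. B. Mann, {\em On linear relations between roots of unity}, Mathematika {\bf 12} (1965).
\bibitem[Mar]{Mar} J. March\'e, {\em The Kauffman skein module at first order}, arXiv preprint.
\bibitem[O]{O} T. Ohtsuki, {\em Ideal points and incompressible surfaces in two-bridge knot complements}, J. Math. Soc. Japan {\bf 46} (1994).
\bibitem[P]{P} J. Porti, {\em Torsion de Reidemeister pour les vari\'et\'es hyperboliques}, Mem. Amer. Math. Soc. {\bf 128} (1997).
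\bibitem[Ri]{Ri} R. Riley, {\em Nonabelian representations of 2-bridge knot groups}, Quart. J. Math. Oxford {\bf 35} (1984).
\bibitem[Ro]{Ro} L. Rozansky, {\em The universal R-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. {\bf 134} (1998).
\bibitem[V]{V} W. A. Veech, {\em Siegel measures}, Ann. of Math. {\bf 148} (1998).
\bibitem[W]{W} E. Witten, {\em On quantum gauge theories in two dimensions}, Comm. Math. Phys. {\bf 141} (1991).
\bibitem[Z]{Z} X. Zhang, {\em The AJ conjecture and connected sums of torus knots}, preprint, arXiv:2603.10235.
\end{thebibliography}

\end{document}
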